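\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amssymb}
\title{Compact extensions of homogeneous actions of higher rank groups and lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{col}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

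\begin{abstract}
We classify the measurable cocycles with values in a compact Lie group over an ergodic action of a higher rank semisimple group on a space $L/\Lambda$ of finite volume. Each of them comes from a central extension of $L$ by a torus, and the extension of the action that it defines is again homogeneous. For smooth bundles this was known in the presence of an invariant connection. By duality, we obtain the same classification for affine actions of lattices. Over compact spaces, the classification holds in the smooth category too.
\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a simply connected Lie group, $\Lambda$ a lattice in $L$, and $X=L/\Lambda$, with its invariant probability measure $m$. Let $H$ be a connected Lie group with a homomorphism $H\to L$ that is injective on Lie algebras, and let $K$ be a compact Lie group. A {\it cocycle} is a Borel map $c:H\times X\to K$ such that
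$$
c(hh',x)=c(h,h'x)c(h',x)
$$
for all $h,h'\in H$ and almost all $x$. For a Borel map $f:X\to K$, the cocycle $c^f(h,x)=f(hx)^{-1}c(h,x)f(x)$ is {\it cohomologous} to $c$. A cocycle defines the {\it compact extension} $h(x,k)=(hx,c(h,x)k)$ on $X\times K$, and cohomology classes correspond to isomorphism classes of measurable principal $K$-bundles with an $H$-action. Our aim is to find all of them.

Compact groups are the targets about which superrigidity says nothing:

\begin{thm}{\bf (Zimmer \cite{z84}; Fisher, Margulis \cite{fm03})}\label{th_z}
Let $G$ be the group of real points of an algebraically simply connected semisimple group whose simple factors have real rank at least $2$. Let $\alpha$ be a cocycle with values in $\mathrm{GL}(N,\R)$ over an ergodic probability preserving action of $G$, and suppose that $\sup_{g\in C}\log^+\|\alpha(g,\cdot)\|$ is integrable for every compact $C\subseteq G$. Then $\alpha$ is cohomologous to $\pi(g)c(g,x)$, where $\pi$ is a representation of $G$, and $c$ is a cocycle with values in a compact group that centralizes $\pi(G)$.
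\end{thm}

An unspecified compact cocycle also enters the definition of the quasi-affine actions, which are the model actions of the Zimmer program (see \cite{fm09} and the survey \cite{fi}). Witte Morris and Zimmer \cite{wz} proved that an ergodic action of a noncompact simple group on a smooth principal $K$-bundle over a homogeneous space is homogeneous, provided that it {\it preserves a connection}. Measurable cocycles are understood over translation actions of dense subgroups of Lie groups, under rigidity hypotheses and mostly for discrete targets (see \cite{io,fu,dv}). For actions with hyperbolic behavior, the closest result is the following one, which holds for all Polish targets of finite type.

\begin{thm}{\bf (Popa, Vaes \cite{pv})}\label{th_pv}
Every cocycle with values in $K$ is cohomologous to a homomorphism for the action of $\Z^n\rtimes\Gamma$ on $\R^n$, where $\Gamma$ has finite index in $\SL(n,\Z)$ and $n\ge5$, and for the action of a lattice of $\SL(n,\R)$ on $l$-frames in $\R^n$, where $n\ge 4l+1$.
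\end{thm}

Say that $H$ is {\it of higher rank type} if its Lie algebra $\fh$ contains a nonzero semisimple subalgebra $\fg$ such that every simple ideal of $\fg$ has real rank at least $2$, and no proper ideal of $\fh$ contains $\fg$. The main case is $\fh=\fg$.

\begin{thm}\label{th_main}
Let $H$ be of higher rank type and ergodic on $X$, and let $c:H\times X\to K$ be a cocycle. Then there exist
\begin{enumerate}
\item a central extension $\hat L\to L$ whose kernel is a torus $T$, and a homomorphism $h\mapsto\hat h:H\to\hat L$ lifting $H\to L$;
\item a continuous homomorphism $\rho:\hat\Lambda\to K$, where $\hat\Lambda$ is the preimage of $\Lambda$;
\item a Borel map $F:\hat L\to K$ with $F(l\lambda)=F(l)\rho(\lambda)$ for $\lambda\in\hat\Lambda$,
\end{enumerate}
such that, for every $h\in H$ and almost every $l\in \hat L$,
\begin{equation}\label{eq_main}
c(h,l\hat\Lambda)=F(\hat hl)F(l)^{-1}.
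\end{equation}
If $H^2(\fl,\R)=0$, where $\fl$ is the Lie algebra of $L$, one can take $T$ trivial.
\end{thm}

\begin{remark}
The map $(l,k)\mapsto(l\hat\Lambda,F(l)k^{-1})$ identifies the extension defined by $c$ with the homogeneous space
\begin{equation}\label{eq_Q}
Q=(\hat L\times K)/\{(\lambda,\rho(\lambda)):\lambda\in\hat\Lambda\}.
\end{equation}
In particular, over ergodic homogeneous actions the compact term in Theorem \ref{th_z} always has the form (\ref{eq_main}).
\end{remark}

Gorodnik \cite{go} studied orbits of a lattice on frames by passing from the action of $\Lambda$ on $L/H$ to the action of $H$ on $L/\Lambda$, where unipotent subgroups are available. We treat lattice actions in the same way. The unipotent subgroups are now used to transport fibers, not to average.

\begin{col}\label{c_dual}
Let $H$ be a closed subgroup of $L$ as in Theorem \ref{th_main}, and let $w:\Lambda\times L/H\to K$ be a cocycle. Then, for some $\hat L$ as above, the pull-back of $w$ to the action of $\hat\Lambda$ on $\hat L/\hat H$ is cohomologous to a homomorphism $\hat\Lambda\to K$. If $H^2(\fl,\R)=0$, then $w$ itself is cohomologous to a homomorphism.
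\end{col}

Let $G$ be a simply connected semisimple Lie group whose simple factors have real rank at least $2$, and let $\Gamma$ be a lattice in $G$. Let $M=L_0/\Lambda_0$, where $\Lambda_0$ is a lattice in a simply connected Lie group $L_0$. Suppose that $G$ acts on $L_0$ by automorphisms $\alpha_g$, that $\alpha_\Gamma$ preserves $\Lambda_0$, and that $g\mapsto(\tau(g),g)$ is a continuous homomorphism $G\to L_0\rtimes G$. We call
$$
\gamma\cdot l\Lambda_0=\tau(\gamma)\alpha_\gamma(l)\Lambda_0
$$
a {\it standard affine action}. The space $M$ is a fiber of the map $L/\Lambda\to G/\Gamma$, where $L=L_0\rtimes G$ and $\Lambda=\Lambda_0\rtimes\Gamma$.

\begin{thm}\label{th_smooth}
Let $P\to M$ be a measurable principal $K$-bundle with a $\Gamma$-action covering an ergodic standard affine action.
\begin{enumerate}
\item $P$ is isomorphic to the restriction to $M$ of a bundle of the form (\ref{eq_Q}). On this restriction, $\Gamma$ acts by affine maps and preserves a connection.
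\item If $M$ is compact, and $P$ and the action are smooth, then the isomorphism is smooth.
\end{enumerate}
Likewise, a smooth $G$-action on a principal $K$-bundle that covers an ergodic action by translations on a compact space $L/\Lambda$ is smoothly isomorphic to (\ref{eq_Q}), and preserves a connection.
\end{thm}

So in higher rank the invariant connection assumed in \cite{wz} exists automatically.

\begin{example}
Let $\Gamma$ and $\Lambda_0$ be lattices in a simple group $G$ as above. Here $\fl=\fg\oplus\fg$, so all compact extensions of the action of $\Gamma$ on $G/\Lambda_0$ come from homomorphisms $\Gamma\times\Lambda_0\to K$. The condition $H^2(\fl,\R)=0$ holds also for $\SL(n,\Z)$ acting on $\mathbb T^n$ with $n\ge3$, and for the spaces of frames in \cite{go}, whose stabilizers are of higher rank type when $l\le n-3$.

In general the torus $T$ is needed. A finite index subgroup of $\Sp(2n,\Z)$, $n\ge2$, acts by automorphisms on a Heisenberg nilmanifold, which is a circle bundle over $\mathbb T^{2n}$ with nonzero real Chern class. If this extension had the form (\ref{eq_Q}) with $T$ trivial, then by Lemma \ref{l_smooth} below it would be smoothly isomorphic to a flat bundle, which is impossible.
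\end{example}

Section \ref{sec_lift} contains general lemmas on lifting subgroups of $L$ to a bundle. In Section \ref{sec_main} we prove Theorem \ref{th_main} and Corollary \ref{c_dual}, taking for granted a regularity theorem (Theorem \ref{th_reg}): over any ergodic homogeneous action of a group with property (T), a measurable cocycle is cohomologous to one that is H\"older continuous in the mean. This is the main new step, and it is carried out in Section \ref{sec_reg}. Section \ref{sec_smooth} deals with Theorem \ref{th_smooth}. Two auxiliary estimates are proved in the Appendix.

For cocycles that are H\"older from the start, the use of stable holonomies and of the relations among them goes back to Katok and Kononenko \cite{kk} and to Damjanovi\'c and Katok \cite{dk}. It is applied to the Zimmer program in \cite{dsvx}. The use of property (T) to compare two nearby cocycles, as in Lemma \ref{l_cent}, is taken from Popa \cite{po} and Ioana \cite{io}.

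\begin{remark}
Theorem \ref{th_reg} applies also to $\Sp(n,1)$ and its lattices, but the arguments of Section \ref{sec_lift} need real rank at least $2$. We do not obtain a classification in rank one.
\end{remark}

\section{Some lifting lemmas}\label{sec_lift}

Embed $K$ in $\mathrm U(N)$, and write $|\cdot|$ for the Hilbert--Schmidt norm on matrices. Let $\cG'$ be the group of transformations
$$
(l,f):(x,k)\mapsto(lx,f(x)k)
$$
of $X\times K$, where $l\in L$ and $f:X\to K$ is measurable. With the topology of $L\times L^2$, it is a Polish group. A cocycle $c$ gives a Borel, and hence continuous, homomorphism $h\mapsto(h,c(h,\cdot))$ from $H$ to $\cG'$.

The center $Z$ of $K$, viewed as a group of constant functions, is central in $\cG'$. Put $\cG=\cG'/Z$. Let $p:\cG\to L$ be the projection and $\sigma:H\to\cG$ the homomorphism given by $c$. On $\ker p$ we use the function
$$
\|f\|_*=\min_{z\in Z}\|f-z\|_2.
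$$
It is continuous, invariant under conjugation by $\cG$, and zero only at the identity.

In this section we assume that $H$ contains a subgroup $A\simeq\R^2$ such that
\begin{enumerate}
\item[(A1)] $\Ad(A)$ is diagonalizable over $\R$ on $\fl$;
\item[(A2)] for $a\in A-\{e\}$, every eigenfunction of $a$ in $L^2(X\times K)$ is constant.
\end{enumerate}
Write $\fl=\bigoplus_\chi\fl_\chi$, where $\Ad(a)$ acts on $\fl_\chi$ by $e^{\chi(a)}$. For $a\in A-\{e\}$, let $\mathcal C_a$ be the centralizer of $\sigma(a)$ in $\cG$, and put
$$
\mathcal U_a=\{\gamma\in\cG:\sigma(a)^n\gamma\sigma(a)^{-n}\to e\hbox{ as }n\to\infty\},\qquad \cP_a=\mathcal C_a\mathcal U_a.
$$
Since $\mathcal C_a$ normalizes $\mathcal U_a$, the set $\cP_a$ is a group. It contains $\sigma(A)$.

\begin{lem}\label{l_inj}
The map $p$ is injective on $\cP_a$.
\end{lem}

\begin{proof}
Let $f$ represent an element of $\mathcal C_a\cap\ker p$. Then for some $z\in Z$,
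$$
f(ax)=zc(a,x)f(x)c(a,x)^{-1}.
$$
So $\varphi(x,k)=k^{-1}f(x)k$ satisfies $\varphi\circ a=z\varphi$. In a basis that diagonalizes $z$, the entries of $\varphi$ are eigenfunctions. By (A2), $\varphi$ is constant, which means that $f$ is a constant element of $Z$. Thus $\mathcal C_a\cap\ker p$ is trivial.

Now let $\gamma=\gamma_0\gamma_1\in\ker p$ with $\gamma_0\in\mathcal C_a$ and $\gamma_1\in\mathcal U_a$. The conjugates $\sigma(a)^n\gamma\sigma(a)^{-n}$ lie in $\ker p$ and converge to $\gamma_0$. Hence $\gamma_0=e$ and $\|\gamma\|_*=\|\gamma_0\|_*=0$.
\end{proof}

Let $\fp_a$ be the set of $v\in\fl$ such that $t\mapsto\exp(tv)$ lifts to a continuous one-parameter subgroup of $\cP_a$. Denote by $j_a$ the inverse of $p|_{\cP_a}$.

\begin{lem}\label{l_lie}
The set $\fp_a$ is a subalgebra, and $j_a$ is a continuous homomorphism on the corresponding connected Lie subgroup.
\end{lem}

\begin{proof}
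The set $\fp_a$ is invariant under $\Ad(p(\cP_a))$. So its span is invariant under $\mathrm{ad}(v)$ for $v\in\fp_a$, and is a subalgebra. Choose a basis $v_1,\ldots,v_k\in\fp_a$ of the span. The products $\exp(t_1v_1)\cdots\exp(t_kv_k)$ give coordinates near $e$ in the corresponding subgroup. Hence this subgroup lies in $p(\cP_a)$, and $j_a$ is continuous on it. It follows that $\fp_a$ equals its span.
\end{proof}

An {\it admissible lift} of $v\in\fl_\chi$ is a continuous one-parameter subgroup $\tilde v(t)$ of $\cG$ over $\exp(tv)$ such that
$$
\sigma(b)\tilde v(t)\sigma(b)^{-1}=\tilde v(e^{\chi(b)}t),\qquad b\in A.
$$
Let $\fm_\chi$ be the set of $v\in\fl_\chi$ that have such a lift.

\begin{lem}\label{l_alg}
If $a\ne e$ and $\chi(a)\le0$, then $\fm_\chi=\fp_a\cap\fl_\chi$, and the only admissible lift of $v\in\fm_\chi$ is $j_a(\exp tv)$. The space $\fm=\bigoplus_\chi\fm_\chi$ is a subalgebra containing $\fh$.
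\end{lem}

\begin{proof}
An admissible lift lies in $\mathcal C_a$ if $\chi(a)=0$, and in $\mathcal U_a$ if $\chi(a)<0$. Conversely, a continuous lift in $\cP_a$ is admissible by Lemma \ref{l_inj}, because $\sigma(A)\subseteq\cP_a$. This gives the first claim.

Since $\dim A=2$, for any two weights $\chi,\chi'$ there is $a\ne e$ with $\chi(a)=0$ and $\chi'(a)\le0$. By Lemma \ref{l_lie}, $\fm_\chi$ is a subspace and $[\fm_\chi,\fm_{\chi'}]\subseteq\fm_{\chi+\chi'}$. Finally, $\sigma(\exp tv)$ is an admissible lift of $v\in\fh\cap\fl_\chi$.
\end{proof}

\begin{pro}\label{p_glue}
If $\fm=\fl$, then $c$ has the form (\ref{eq_main}).
\end{pro}

\begin{proof}
For $a\ne e$, let $L_a^-$, $L_a^0$, $L_a^+$ be the connected subgroups whose Lie algebras are the sums of the $\fl_\chi$ with $\chi(a)<0$, $\chi(a)=0$, $\chi(a)>0$. Then $j_a$ is defined on $L_a^-L_a^0$, and $j_{a^{-1}}$ on $L_a^0L_a^+$. By Lemma \ref{l_alg}, all these homomorphisms agree on one-parameter subgroups of weight vectors. So they agree on every connected subgroup that lies in their domains and is generated by such one-parameter subgroups. We denote them all by $j$. Define a germ of a continuous section of $p$ at $e$ by
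$$
J_a(u_-u_0u_+)=j(u_-)j(u_0)j(u_+),\qquad u_\pm\in L_a^\pm,\ u_0\in L^0_a.
$$

Let $b$ be so close to $a$ that $\chi(b)$ has the sign of $\chi(a)$ whenever $\chi(a)\neq0$. A small $u_0\in L_a^0$ is a product $u_-'u_0'u_+'$, with $u_0'\in L_b^0$ and $u'_\pm\in(L_a^0\cap L_b^\pm)^\circ$. Therefore
$$
J_b(u_-u_0u_+)=j(u_-u_-')j(u_0')j(u_+'u_+)=j(u_-)j(u_0)j(u_+).
$$
So the germ $J_a$ is locally constant in $a$. As $A-\{e\}$ is connected, it is a single germ $J$.

For small $w\in L_a^-L_a^0$ and small $u$, the definition of $J_a$ gives $J(wu)=j(w)J(u)$. Every weight vector is tangent to some $L_a^-L_a^0$. Writing a small $w\in L$ as a product of exponentials of weight vectors, we get $J(wu)=J(w)J(u)$. Since $L$ is simply connected, $J$ extends to a continuous homomorphism $L\to\cG$ with $p\circ J=\mathrm{id}$. By uniqueness of admissible lifts, its composition with $H\to L$ is $\sigma$.

The preimage of $J(L)$ in $\cG'$ is an extension of $L$ by the compact Lie group $Z$, so it is a Lie group \cite{iw}. Let $\hat L$ be its identity component. It maps onto $L$, and the kernel $T$ is connected because $L$ is simply connected. Put $\hat h=(h,c(h,\cdot))\in\hat L$.

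The inclusion $\hat L\subseteq\cG'$ defines a cocycle $\hat c$ over the transitive action of $\hat L$ on $X$. We may assume that $\hat c$ satisfies the cocycle identity everywhere \cite[\S4.2 and Appendix B]{z84}. Then $F(l)=\hat c(l,e\Lambda)$ and $\rho=F|_{\hat\Lambda}$ are as required.
\end{proof}

\section{Extensions of homogeneous actions}\label{sec_main}

\subsection{Choice of subgroups}

Each simple ideal of $\fg$ contains a copy of $\mathfrak{sl}(3,\R)$ or $\mathfrak{sp}(4,\R)$ \cite[\S1.6]{bhv}. An ideal of $\fh$ containing these copies contains $\fg$. So we may assume that $\fg$ is their direct sum.

Let $\Gamma_0$ be the preimage, in the simply connected group of $\fg$, of the corresponding product of groups $\SL(3,\Z)$ and $\Sp(4,\Z)$. It has property (T) \cite[\S1.7]{bhv}, and it acts through a homomorphism to $H$. In each factor choose a nonzero $\R$-diagonalizable element whose exponential is an integral matrix, and complete it to a basis of a split Cartan subalgebra. Summing over the factors, we obtain two commuting elements $Y_0,Y_1\in\fg$. Put $a_0=\exp Y_0\in\Gamma_0$ and $A=\exp(\R Y_0+\R Y_1)$. Then (A1) holds, and every $a\in A-\{e\}$ is nontrivial in every factor.

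\begin{lem}\label{l_mau}
In a unitary representation of $H$, every eigenvector of an element $a\in A-\{e\}$ is fixed by $H$.
\end{lem}

\begin{proof}
This is the Mautner phenomenon. If $\xi$ is an eigenvector, then $\|u\xi-\xi\|=\|a^nua^{-n}\xi-\xi\|$ for all $n\in\Z$. So $\xi$ is fixed by $\exp(\fh\cap\fl_\chi)$ whenever $\chi(a)\ne0$. These spaces generate an ideal of $\fh$ containing $\fg$, and this ideal is $\fh$.
\end{proof}

In particular, $\Gamma_0$ is ergodic on $X$. By \cite[Corollary 3.8]{z76}, after replacing $c$ by a cohomologous cocycle and $K$ by a closed subgroup, we may assume that $H$ is ergodic on $X\times K$. Then (A2) follows from Lemma \ref{l_mau}. These replacements do not affect the conclusion of Theorem \ref{th_main}.

\subsection{Lifting the Lie algebra}

Let $|u|$ be the distance from $u\in L$ to $e$ in a right invariant Riemannian metric. For a vector-valued function $\theta\in L^2(X)$, put
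$$
d_\theta(u)=\|\theta(u\,\cdot)-\theta\|_2.
$$
By Theorem \ref{th_reg} below, applied to $\Gamma_0$, we may replace $c$ by a cohomologous cocycle such that, for some $C,\vartheta>0$,
\begin{equation}\label{eq_hold}
d_{c(a_0,\cdot)}(u)\le C|u|^\vartheta,\qquad u\in L.
\end{equation}

\begin{lem}\label{l_stable}
If $\chi(a_0)<0$, then $\fm_\chi=\fl_\chi$.
\end{lem}

\begin{proof}
Let $v\in\fl_\chi$, $u=\exp(tv)$ and $u_n=a_0^nua_0^{-n}$. Conjugating $(u_n,1)\in\cG'$ by the inverse of $(a_0^n,c(a_0^n,\cdot))$ gives the one-parameter group $(u,f_{n,t})$, where
$$
f_{n,t}(x)=c(a_0^n,ux)^{-1}c(a_0^n,x).
$$
By the cocycle identity and (\ref{eq_hold}),
$$
\|f_{n+1,t}-f_{n,t}\|_2=d_{c(a_0,\cdot)}(u_n)\le C'|t|^\vartheta e^{n\vartheta\chi(a_0)}.
$$
So $f_{n,t}$ converges, locally uniformly in $t$, and the limit defines a continuous one-parameter subgroup $\tilde v(t)$ of $\cG$. By construction,
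$$
\sigma(a_0)\tilde v(t)\sigma(a_0)^{-1}=\tilde v(e^{\chi(a_0)}t).
$$
Hence $\tilde v(t)\in\mathcal U_{a_0}$, and Lemma \ref{l_alg} applies.
\end{proof}

\begin{lem}\label{l_cent}
The centralizer of $\fg$ in $\fl$ is contained in $\fm$.
\end{lem}

\begin{proof}
Let $v$ centralize $\fg$, and let $z=\exp(tv)$. The formula
$$
(\Pi(g)\zeta)(gx)=c(g,zx)\zeta(x)c(g,x)^{-1}
$$
defines a unitary representation of $\Gamma_0$ on matrix-valued functions in $L^2(X)$. An element $g$ moves the constant function $1$ by $d_{c(g,\cdot)}(z)$, which tends to $0$ with $t$. By property (T), there is an invariant vector $\zeta_t$ with $\|\zeta_t-1\|_2\to0$ as $t\to0$.

The function $\mathrm{dist}(\zeta_t(x),K)$ is $\Gamma_0$-invariant, hence constant, and it is at most $\|\zeta_t-1\|_2$. So for small $t$ there is a unique point $f_t(x)\in K$ nearest to $\zeta_t(x)$. By uniqueness $f_t$ is $\Pi$-invariant, and $|f_t-1|\le2|\zeta_t-1|$. Thus $(z,f_t)$ defines an element of $\mathcal C_{a_0}$ that tends to $e$ as $t\to0$. By Lemma \ref{l_inj}, $t\mapsto j_{a_0}(\exp tv)$ is a continuous homomorphism. So $v\in\fp_{a_0}\cap\fl_0=\fm_0$.
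\end{proof}

\begin{proof}[Proof of Theorem \ref{th_main}]
By Lemma \ref{l_alg}, $\fm$ is a $\fg$-submodule of $\fl$. Let $V$ be an irreducible submodule of $\fl$. If $V$ is trivial, then $V\subseteq\fm$ by Lemma \ref{l_cent}. Otherwise $Y_0$ acts on $V$ by a nonzero diagonalizable operator of trace zero, so it has a negative eigenvalue. By Lemma \ref{l_stable}, $V\cap\fm\ne0$, and again $V\subseteq\fm$. Hence $\fm=\fl$, and Proposition \ref{p_glue} gives (\ref{eq_main}).

If $H^2(\fl,\R)=0$, then $\hat L=L\times T$. The ideal $[\fh,\fh]$ contains $\fg$, so $\fh$ is perfect and $\hat h\in L\times\{e\}$. It remains to restrict $F$ and $\rho$. For the restriction of $F$ we use that $F(lz)=F(l)\rho(z)$ for $z\in T$, so that the right side of (\ref{eq_main}) is $T$-invariant.
\end{proof}

\subsection{Duality}

\begin{proof}[Proof of Corollary \ref{c_dual}]
Choose a Borel fundamental domain $D$ for $\Lambda$ in $L$. Define $b:L\to K$ by $b(l\lambda^{-1})=w(\lambda,l^{-1}H)$ for $l\in D$. By the cocycle identity,
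$$
b(l\lambda^{-1})=w(\lambda,l^{-1}H)b(l)
$$
for almost all $l\in L$. Since $(hl)^{-1}H=l^{-1}H$, the formula
$$
c(h,l\Lambda)=b(hl)^{-1}b(l)
$$
defines a cocycle over the action of $H$ on $X$.

Apply Theorem \ref{th_main} to $c$, lift $b$ to $\hat L$, and put $\Phi=bF$. By (\ref{eq_main}), $\Phi$ is left $\hat H$-invariant, so it is a function of $y=l^{-1}\hat H$. Also $\Phi(l\lambda^{-1})=w(\lambda,l^{-1}H)\Phi(l)\rho(\lambda)^{-1}$ for $\lambda\in\hat\Lambda$. In other words, $w(\lambda,y)=\Phi(\lambda y)\rho(\lambda)\Phi(y)^{-1}$.
\end{proof}

\section{Regularity theorem}\label{sec_reg}

In this section $\Gamma$ is an arbitrary countable group with property (T).

\begin{thm}\label{th_reg}
Let $\Gamma$ act ergodically on $X$ through a homomorphism $\Gamma\to L$. Then there is $\vartheta>0$ such that every cocycle $\Gamma\times X\to K$ is cohomologous to a cocycle $c$ with
$$
d_{c(g,\cdot)}(u)\le C_g|u|^\vartheta,\qquad g\in\Gamma,\ u\in L.
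$$
\end{thm}

\subsection{Moduli of continuity}

Let $B_r=\{u\in L:|u|\le r\}$, and let $\beta_r$ be the normalized Haar measure on $B_r$. Recall that $L$ is unimodular. For $g\in L$ put $\kappa_g=\max(\|\Ad\,g\|,\|\Ad\,g^{-1}\|)$. For a bounded vector-valued function $\theta$ on $X$, put $w_\theta(r)=\sup_{B_r}d_\theta$. Since $d_\theta$ is subadditive,
\begin{equation}\label{eq_w}
w_\theta(Mr)\le\lceil M\rceil w_\theta(r),\qquad w_{\theta\circ g}(r)\le\lceil\kappa_g\rceil w_\theta(r).
\end{equation}

We shall pass from averages to suprema as follows. Let $r\le1$, and let $\Psi\ge0$ be a Borel function on $L$ with $\Psi(u)\le2\Psi(v^{-1})+2\Psi(uv)+b$ for all $u,v\in B_r$. Averaging over $v$ gives
\begin{equation}\label{eq_sup}
\sup_{B_r}\Psi\le C\Big(\int\Psi^2\,d\beta_{2r}\Big)^{1/2}+b,
\end{equation}
with $C$ depending only on $L$.

The next two lemmas are proved in the Appendix.

\begin{lem}\label{l_kernel}
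There are probability measures $\omega_t$ on $L$, $t>0$, and a constant $C$ with the following properties. Let $m_t$ be the law of $(x,ux)$ under $m\times\omega_t$, and put
$$
D_\theta(t)=\int|\theta(x)-\theta(y)|^2\,dm_t,\qquad \theta_t=\int\theta(u\,\cdot)\,d\omega_t(u).
$$
\begin{enumerate}
\item[(a)] If $t\le1$, then $\beta_{2t}\le C\omega_t$ and $D_\theta(t)\le Cw_\theta(t)^2$.
\item[(b)] $D_\theta$ is nondecreasing, and $\|\theta-\theta_t\|_2^2\le D_\theta(t)$.
\item[(c)] $D_\theta(t/\kappa_g)\le D_{\theta\circ g}(t)\le D_\theta(\kappa_gt)$ for $g\in L$.
\item[(d)] $D_{\theta_t\circ g}(t)\le2\kappa_g^2\,(D_\theta(2t)-D_\theta(t))$ for $g\in L$.
\end{enumerate}
\end{lem}

\begin{lem}\label{l_anchor}
For $t>0$ there is a random Borel map $y:X\to X$ such that $y(x)$ has the law of $vx$, where $v$ has law $\beta_t$, and for all $\theta$ and $u\in B_t$,
$$
\E\int|\theta(y(ux))-\theta(y(x))|^2\,dm(x)\le\frac{\vol(B_t\triangle B_tu)}{\vol(B_t)}\,w_\theta(3t)^2.
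$$
\end{lem}

Fix a finite symmetric generating set $S\ni e$ of $\Gamma$, and let $\mu$ be the uniform measure on $S$. By property (T) and ergodicity, averaging over $\mu$ has norm $\varrho<1$ on the functions of mean zero in $L^2(X)$. For a cocycle $c$ put
$$
W_c(r)=\max_{s\in S}w_{c(s,\cdot)}(r).
$$

\begin{pro}\label{p_step}
There is $R\ge2$ with the following property. If $c$ is a cocycle, $r\le1/R$ and $W_c(r)\le1/R$, then some $f:X\to K$ satisfies
$$
\|f-1\|_2\le R\,W_c(r),\qquad W_{c^f}(r/R)\le\tfrac12W_c(r).
$$
\end{pro}

\begin{proof}[Proof of Theorem \ref{th_reg}]
Translations are continuous in $L^2(X)$. So for a given cocycle $c_0$ there is $r_0\le1/R$ with $W_{c_0}(r_0)\le1/R$. Iterating the proposition, we obtain $f_j$ and $c_{j+1}=c_j^{f_j}$ with
$$
W_{c_j}(r_0R^{-j})\le2^{-j}/R,\qquad\|f_j-1\|_2\le2^{-j}.
$$
The product $f_0f_1\cdots$ converges in $L^2$ to a map $f:X\to K$. The cocycle $c=c_0^f$ satisfies $\|c(s,\cdot)-c_j(s,\cdot)\|_2\le4\cdot2^{-j}$ for $s\in S$. Hence $W_c(r_0R^{-j})\le9\cdot2^{-j}$. This proves the estimate on $S$ with $\vartheta=\log2/\log R$. It extends to $\Gamma$ by the cocycle identity and (\ref{eq_w}).
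\end{proof}

\subsection{Proof of Proposition \ref{p_step}}

Suppose that the statement fails for each integer $R=k\ge2$. Let $c$ and $r$ be a counterexample for $k$, and put $\eps=W_c(r)$. Then $0<\eps\le1/k$ and $r\le1/k$. We omit $k$ from the notation, and $o(\cdot)$ refers to $k\to\infty$. We discard a $\Gamma$-invariant null set so that the cocycle identity holds everywhere.

Define
$$
\phi_g(x,y)=c(g,x)^{-1}c(g,y),\qquad\theta_{g,h}(x)=c(g,x)c(h,x)^{-1}.
$$
The following identities are immediate:
\begin{gather}
\phi_g(x,z)=\phi_g(x,y)\phi_g(y,z),\qquad \phi_g(hx,hy)=c(h,x)\phi_{gh}(x,y)c(h,y)^{-1},\label{eq_id1}\\
|\phi_g(x,y)-\phi_h(x,y)|=|\theta_{g,h}(x)-\theta_{g,h}(y)|,\qquad\theta_{g\gamma,h\gamma}=\theta_{g,h}\circ\gamma.\label{eq_id2}
\end{gather}
For a finitely supported probability measure $\nu$ on $\Gamma$, put $\phi_\nu=\sum_g\nu(g)\phi_g$, and let $\nu h$ be the image of $\nu$ under $g\mapsto gh$. We shall show that, at a suitable scale, one such average behaves like an invariant flat connection.

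\smallskip
{\it Step 1: choice of a scale.} Write $D_{g,h}$ for $D_{\theta_{g,h}}$. By (\ref{eq_w}) and Lemma \ref{l_kernel}(a), there are constants $C_{g,h}$, independent of $k$, with $D_{g,h}(r)\le C_{g,h}\eps^2$. Choose positive weights $p_{g,h}$ with sum $1$. The function
$$
\sum_{g,h}p_{g,h}\,\frac{D_{g,h}(\cdot)}{C_{g,h}\eps^2}
$$
is nondecreasing on $[r/\sqrt k,r]$ and takes values in $[0,1]$. Divide this interval into $\lceil\sqrt{\log k}\,\rceil$ parts of equal logarithmic length. Let $t$ be the logarithmic midpoint of a part on which the increment is least. Then $r/k=o(t)$, $t\le r$, and
\begin{equation}\label{eq_gap}
D_{g,h}(Mt)-D_{g,h}(t/M)=o(\eps^2)\qquad\hbox{for all fixed }g,h\in\Gamma,\ M\ge1.
\end{equation}
Denote the norm of $L^2(m_t)$ by $\|\cdot\|_t$.

\smallskip
{\it Step 2: property (T).} Passing to a subsequence, we may assume that the limits
$$
\psi(g,h)=\lim\eps^{-2}\|\phi_g-\phi_h\|_t^2=\lim\eps^{-2}D_{g,h}(t)
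$$
exist. The kernel $\psi$ is conditionally of negative type. By (\ref{eq_id2}), (\ref{eq_gap}) and Lemma \ref{l_kernel}(c), $\psi(g\gamma,h\gamma)=\psi(g,h)$. Hence there are an affine isometric action of $\Gamma$ on a Hilbert space and a point $b$ with $\psi(g,h)=\|g^{-1}b-h^{-1}b\|^2$. By property (T), this action has a fixed point \cite[\S\S2.10--2.12]{bhv}.

By the mean ergodic theorem, $b_n=\sum_g\mu^n(g)g^{-1}b$ converges to a fixed point $b_\infty$, where $\mu^n$ is the convolution power. Moreover $\|h^{-1}b_n-b_\infty\|=\|b_n-b_\infty\|$ for all $h$. Distances between convex combinations of the points $g^{-1}b$ are determined by $\psi$. So, given $\delta>0$, there is $n$ such that
\begin{equation}\label{eq_harm}
\lim\eps^{-1}\|\phi_{\mu^ph}-\phi_{\mu^p}\|_t\le\delta\qquad\hbox{for all }p\ge n,\ h\in\Gamma.
\end{equation}
We choose $\delta$ at the end. The constants $C_1,C_2,\ldots$ below depend only on $L$, $K$ and $S$.

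\smallskip
{\it Step 3: the variance is small.} For $p\ge n$ put
$$
q(x,y)=\sum_h\mu^p(h)\,|\phi_h(x,y)-\phi_{\mu^p}(x,y)|^2\le N.
$$
We claim that $p$ can be fixed so that
\begin{equation}\label{eq_var}
\limsup\eps^{-1}\|q\|_t\le2\sqrt N\,\delta.
\end{equation}

Let $\nu=\mu^n$ and $\Theta=(\sqrt{\nu(g)}\,c(g,\cdot))_g$. Put $B=|\Theta-\Theta_t|^2$. Then $B\le4N$, and by Lemma \ref{l_kernel}(b), $\int B\,dm\le C(n)\eps^2$. By (\ref{eq_id1}) and convexity,
\begin{align*}
|\phi_h-\phi_{\nu h}|^2(x,y)&=|1-\phi_\nu|^2(hx,hy)\le|\Theta(hx)-\Theta(hy)|^2\\
&\le3B(hx)+3B(hy)+3|\Theta_t(hx)-\Theta_t(hy)|^2.
\end{align*}
The variance $q$ is at most the mean square distance from $\phi_h$ to $\phi_\nu$. Therefore
$$
q(x,y)\le6B'(x)+6B'(y)+\min(N,U(x,y)),
$$
where $B'=\sum_h\mu^p(h)B\circ h$ and
$$
U(x,y)=\sum_h\mu^p(h)\Big(6|\Theta_t(hx)-\Theta_t(hy)|^2+2|\phi_{\nu h}-\phi_\nu|^2(x,y)\Big).
$$
By Lemma \ref{l_kernel}(d), (\ref{eq_gap}) and (\ref{eq_harm}), $\int U\,dm_t\le2\delta^2\eps^2+o(\eps^2)$. So $\|\min(N,U)\|_t\le\sqrt{2N}\,\delta\eps+o(\eps)$. By the spectral gap,
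$$
\|B'\|_2\le\int B\,dm+\varrho^p\|B\|_2\le o(\eps)+\varrho^p\sqrt{4NC(n)}\;\eps.
$$
Both marginals of $m_t$ equal $m$. So (\ref{eq_var}) holds when $p$ is large. Fix such a $p$, and write $\phi=\phi_{\mu^p}$. This matrix has operator norm at most $1$.

\smallskip
{\it Step 4: an approximate connection.} By (\ref{eq_id1}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq_triple}
|\phi(x,z)-\phi(x,y)\phi(y,z)|\le\tfrac12\big(q(x,y)+q(y,z)\big).
\end{equation}
We also have
\begin{equation}\label{eq_near}
\mathrm{dist}(\phi(x,y),K)\le C_1q(x,y).
\end{equation}
To see this, pick $k_0=\phi_g(x,y)$ with $|k_0-\phi|^2\le q$. The mean square distance from $\phi_h$ to $k_0$ is at most $2q$. Since $K$ is a compact submanifold, $\phi$ lies within $O(q)$ of the affine tangent space of $K$ at $k_0$. The projection of $\phi$ to this space is within $\sqrt q$ of $k_0$, and hence within $O(q)$ of $K$.

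For $s\in S$ put
$$
\Delta_s(x,y)=|\phi_{\mu^ps}-\phi|(x,y)=|\phi(sx,sy)c(s,y)-c(s,x)\phi(x,y)|.
$$
We claim that for large $k$,
\begin{equation}\label{eq_unif}
\|q(\cdot,u\,\cdot)\|_2+\|\Delta_s(\cdot,u\,\cdot)\|_2\le C_2\delta\eps\qquad\hbox{for all }u\in B_t,\ s\in S.
\end{equation}
By (\ref{eq_id2}),
$$
q(x,y)=\tfrac12\sum_{g,h}\mu^p(g)\mu^p(h)|\theta_{g,h}(x)-\theta_{g,h}(y)|^2,
$$
so $\sqrt q$ is a pseudometric. Thus $\Psi(u)=\|q(\cdot,u\,\cdot)\|_2$ satisfies $\Psi(uv)\le2\Psi(u)+2\Psi(v)$. By (\ref{eq_sup}), Lemma \ref{l_kernel}(a) and (\ref{eq_var}), $\Psi=O(\delta\eps)$ on $B_t$. The same then holds on $B_{2\kappa t}$, where $\kappa=\max_{s\in S}\kappa_s$. Next, (\ref{eq_triple}) for $(x,y,z)$ and for $(sx,sy,sz)$ gives
$$
\Delta_s(x,z)\le\Delta_s(x,y)+\Delta_s(y,z)+q(x,y)+q(y,z)+q(sx,sy)+q(sy,sz).
$$
Take $y=v^{-1}x$ and $z=ux$ with $u,v\in B_t$. Then (\ref{eq_sup}) applies to $\|\Delta_s(\cdot,u\,\cdot)\|_2$ with $b=O(\delta\eps)$. Together with (\ref{eq_harm}), this proves (\ref{eq_unif}).

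\smallskip
{\it Step 5: the change of cocycle.} Let $y(\cdot)$ be the random map of Lemma \ref{l_anchor}. Let $f(x)$ be a Borel choice of a point of $K$ nearest to $\phi(x,y(x))$. Put $\Theta'=(\sqrt{\mu^p(g)}\,c(g,\cdot))_g$. Then $w_{\Theta'}(3t)\le C(p)\eps$, and
$$
|\phi(x,y)-\phi(x,y')|\le|\Theta'(y)-\Theta'(y')|.
$$
Since $\phi(x,x)=1$, we get
\begin{equation}\label{eq_size}
\E\|f-1\|_2^2\le4C(p)^2\eps^2.
\end{equation}

In the rest of this step, $\xi\approx\xi'$ means that $\E\|\xi-\xi'\|_2^2=O(\delta^2\eps^2)$ for large $k$, uniformly in $u$, with a constant depending only on $L$, $K$ and $S$. Let $|u|\le2\kappa r/k$ and $x'=ux$. As $|u|=o(t)$ and $t\to0$, we have $\vol(B_t\triangle B_tu)=o(\vol(B_t))$. By Lemma \ref{l_anchor} and (\ref{eq_triple})--(\ref{eq_unif}),
$$
f(x')\approx\phi(x',y(x'))\approx\phi(x',y(x))\approx\phi(x',x)\phi(x,y(x))\approx\phi(x',x)f(x).
$$
Now let $|u|\le2r/k$ and $s\in S$. Apply this relation to $u$ and to $sus^{-1}$, and use (\ref{eq_unif}):
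\begin{align*}
c(s,x')f(x')&\approx c(s,x')\phi(x',x)f(x)\approx\phi(sx',sx)c(s,x)f(x)\\
&=\phi(sx',sx)f(sx)c^f(s,x)\approx f(sx')c^f(s,x).
\end{align*}
This says that $c^f(s,x')\approx c^f(s,x)$. Hence
\begin{equation}\label{eq_last}
\E\sum_{s\in S}\int d_{c^f(s,\cdot)}(u)^2\,d\beta_{2r/k}(u)\le C_3\delta^2\eps^2.
\end{equation}

By Markov's inequality, some realization of $f$ satisfies (\ref{eq_size}) and (\ref{eq_last}) without the expectations, with the right sides multiplied by $3$. For this $f$ we have $\|f-1\|_2\le4C(p)\eps$, and $W_{c^f}(r/k)\le C_4\delta\eps$ by (\ref{eq_sup}). Take $\delta=1/(2C_4)$. For large $k$, this contradicts the choice of $c$ and $r$. The proposition follows. \qed

\section{Smooth extensions}\label{sec_smooth}

We return to the notation of Theorem \ref{th_smooth}. Put $\iota(g)=(\tau(g),g)$. The group $G$ acts on the Lie algebra $\fl_0$ of $L_0$ by $\Ad\circ\iota$, and $\gamma(\exp(v)x)=\exp(\gamma v)\gamma x$ for $\gamma\in\Gamma$ and $x\in M$. The interpolation argument in the next proof is that of Fisher and Margulis \cite{fm05}.

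\begin{lem}\label{l_smooth}
Let $M$ be compact and the standard affine action of $\Gamma$ ergodic. Let $E\to M$ be a smooth Hermitian vector bundle with a smooth unitary $\Gamma$-action covering it. Then every invariant measurable section of $E$ is smooth. Consequently, every measurable $\Gamma$-isomorphism between smooth principal $K$-bundles over $M$ is smooth.
\end{lem}

\begin{proof}
Pointwise inner products of invariant sections are constant. So the invariant sections are bounded and form a finite-dimensional space. Let $\xi$ be one of them, and let $\nabla$ be a unitary connection on $E$.

Let $v\in\fl_0$ and $\gamma=s_n\cdots s_1$, with the $s_j$ in a fixed finite subset of $\Gamma$. Put $v_j=s_j\cdots s_1v$. Trivialize $E$ by parallel transport along each of the curves $\exp(tv_j)s_j\cdots s_1x$. Then $s_j$ becomes a unitary matrix function of $t$ whose $i$-th derivative is $O(|v_{j-1}|^i)$. By the Leibniz rule, every smooth section $\varphi$ satisfies
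\begin{equation}\label{eq_leib}
\|\nabla_v^k(\gamma^{-1}\varphi)\|_2\le C_k\sum_{i=0}^k\Big(\sum_{j<n}|v_j|\Big)^{k-i}\|\nabla_{v_n}^i\varphi\|_2.
\end{equation}

Suppose first that $\gamma^nv\to0$ for some $\gamma\in\Gamma$. The convergence is exponential, so (\ref{eq_leib}) gives
$$
\limsup_n\|\nabla_v^k(\gamma^{-n}\varphi)\|_2\le C\|\varphi\|_2,
$$
with $C$ independent of $\varphi$. Also $\|\gamma^{-n}\varphi-\xi\|_2=\|\varphi-\xi\|_2$. Letting $\varphi\to\xi$, we conclude that $\nabla_v^k\xi\in L^2$ for all $k$.

Suppose next that $G$ fixes $v$. Let $\varphi_n$ be the average of $\gamma\varphi$ over $\mu^n$, with $\mu$ as in Section \ref{sec_reg}. By property (T), $\varphi_n$ converges exponentially fast in $L^2$ to the projection of $\varphi$ onto the invariant sections. By (\ref{eq_leib}), $\|\nabla_v^{2k}\varphi_n\|_2$ grows at most polynomially. Since $\nabla_v$ is skew-symmetric,
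$$
\|\nabla_v^k(\varphi_{n+1}-\varphi_n)\|_2^2\le\|\varphi_{n+1}-\varphi_n\|_2\,\|\nabla_v^{2k}(\varphi_{n+1}-\varphi_n)\|_2.
$$
So $\nabla_v^k\varphi_n$ converges in $L^2$. The projections of smooth sections are dense in the finite-dimensional space of invariant sections, so they fill it. Again $\nabla_v^k\xi\in L^2$.

Vectors of these two kinds span $\fl_0$. Indeed, the span $V$ of the vectors of the first kind is $\Gamma$-invariant, and hence $G$-invariant by the Borel density theorem. On $\fl_0/V$, all eigenvalues of elements of $\Gamma$ have modulus one. Since $\Gamma$ contains $\R$-regular elements \cite{pr}, $G$ acts trivially on $\fl_0/V$, and $V$ has a complement fixed by $G$.

For a basis $(u_i)$ of such vectors, the operator $\sum_i\nabla_{u_i}^{2k}$ is elliptic of order $2k$. Hence $\xi$ lies in every Sobolev space. For the last claim, apply this to $E=\mathrm{Hom}(P_1\times_K\C^N,P_2\times_K\C^N)$.
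\end{proof}

\begin{proof}[Proof of Theorem \ref{th_smooth}]
The map $(g,l\Lambda_0)\mapsto\iota(g)l\Lambda$ identifies $G\times_\Gamma M$ with $X=L/\Lambda$. So $G$ is ergodic on $X$. By Theorem \ref{th_main}, the bundle $G\times_\Gamma P$ is measurably isomorphic to a bundle $Q$ as in (\ref{eq_Q}), and $Q=G\times_\Gamma(Q|_M)$. The isomorphism is $G$-equivariant. In the coordinates $(g,x)\in G\times M$ it is therefore essentially independent of $g$, and it gives a $\Gamma$-isomorphism $P\to Q|_M$.

The space $Q|_M$ is a homogeneous space of $\hat L_0\times K$, where $\hat L_0$ is the preimage of $L_0$. An element $\gamma$ acts on it by the affine map
$$
(l,k)\mapsto\big(\widehat{\iota(\gamma)}\,l\,\gamma'^{-1},\;k\rho(\gamma')^{-1}\big),
$$
where $\gamma'\in\hat\Lambda$ lies over $(e,\gamma)\in\Lambda$. Choose a $G$-invariant complement to the Lie algebra of $T$ in that of $\hat L$. Its right translates form a $G$-invariant connection on the $\hat\Lambda$-bundle $\hat L\to X$. This induces invariant connections on $Q$ and $Q|_M$, and proves (1). Part (2) follows from Lemma \ref{l_smooth}.

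Finally, consider a smooth $G$-bundle over a compact space $L/\Lambda$. Theorem \ref{th_main}, applied to $G$, gives a measurable isomorphism with some $Q$. If some factors of $G$ act trivially on $L/\Lambda$, they act on the fibers through homomorphisms to $K$, hence trivially, and can be discarded. Any lattice $\Gamma$ of $G$ acts on $L/\Lambda$ by a standard affine action with $\alpha$ trivial, and this action is ergodic by Moore's theorem. So the isomorphism is smooth by Lemma \ref{l_smooth}.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{l_kernel}]
Let $(Y_i)$ be an orthonormal basis of $\fl$, let $\Omega=-\sum_iY_i^2$, and let $p_s$ be the corresponding heat kernel on $L$. Define
$$
\omega_t=\int_0^\infty e^{-s}p_{st^2}\,ds.
$$
This is a symmetric probability measure, and it acts on $L^2(X)$ as $(1+t^2\Omega)^{-1}$.

By the two-sided Gaussian estimates for small times \cite[Chapter V]{vsc}, for $s\le1$ we have $p_s(u)\ge C^{-1}s^{-\dim L/2}$ when $|u|\le3\sqrt s$, and $\int|u|^2p_s\le Cs$. By the semigroup property, $\int|u|^2p_s\le C(s+s^2)$ for all $s$. Hence, for $t\le1$, we have $\beta_{2t}\le C\omega_t$ and $\int|u|^2d\omega_t\le Ct^2$. Since $d_\theta(u)\le(1+|u|/t)w_\theta(t)$, this proves (a).

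Let $\varsigma$ be the spectral measure of $\theta$ for $\Omega$, and let $\mathcal E(\eta)=\sum_i\|Y_i\eta\|_2^2$. Then
\begin{equation}\label{eq_K}
\tfrac12D_\theta(t)=\int\frac{t^2\lambda}{1+t^2\lambda}\,d\varsigma(\lambda)=\min_\eta\big(\|\theta-\eta\|_2^2+t^2\mathcal E(\eta)\big),
\end{equation}
and the minimum is attained at $\eta=\theta_t$. This gives (b). Since $\mathcal E(\eta\circ g^{\pm1})\le\kappa_g^2\mathcal E(\eta)$, it also gives (c). Finally, by (\ref{eq_K}), $D_{\theta_t\circ g}(t)\le2t^2\mathcal E(\theta_t\circ g)\le2\kappa_g^2t^2\mathcal E(\theta_t)$, and
$$
t^2\mathcal E(\theta_t)=\int\frac{t^2\lambda}{(1+t^2\lambda)^2}\,d\varsigma\le\int\frac{6t^2\lambda}{(1+t^2\lambda)(1+4t^2\lambda)}\,d\varsigma=D_\theta(2t)-D_\theta(t).
$$
This proves (d).
\end{proof}

\begin{proof}[Proof of Lemma \ref{l_anchor}]
We use correlated sampling, as in Kleinberg and Tardos \cite{kt}. Let $k_x$ be the density, with respect to $m$, of the image of $\beta_t$ under $v\mapsto vx$. Put $\mathcal A_x=\{(z,h):0<h<k_x(z)\}$. This set has measure $1$ in $X\times(0,\infty)$. Take a Poisson process of unit intensity on $X\times(0,\infty)\times(0,\infty)$, and regard the last coordinate as time. Let $y(x)$ be the $X$-coordinate of the first point that falls in $\mathcal A_x$. Then $y(x)$ has density $k_x$.

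Let $x'=ux$, and consider the first point that falls in $\mathcal A_x\cup\mathcal A_{x'}$. If it lies in the intersection, then $y(x)=y(x')$. If it lies in $\mathcal A_x-\mathcal A_{x'}$, it determines $y(x)$, while $y(x')$ is independent of it and has density $k_{x'}$. The remaining case is symmetric. So, off the diagonal, the law of $(y(x),y(x'))$ has density at most
$$
(k_x-k_{x'})_+\otimes k_{x'}+k_x\otimes(k_{x'}-k_x)_+.
$$
The measure $(k_x-k_{x'})_+m$ is dominated by the image under $v\mapsto vx$ of Haar measure on $B_t-B_tu$, divided by $\vol(B_t)$. The same holds with $x$ and $x'$ exchanged and with $B_tu-B_t$. For $v\in B_t$ and $v'\in B_tu$,
$$
\int|\theta(vx)-\theta(v'x)|^2\,dm(x)=d_\theta(v'v^{-1})^2\le w_\theta(3t)^2.
$$
Integrating over $v$ and $v'$ proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bhv} B.~Bekka, P.~de la Harpe, A.~Valette, {\it Kazhdan's property (T)}. Cambridge University Press, 2008.

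\bibitem{dk} D.~Damjanovi\'c, A.~Katok, Periodic cycle functionals and cocycle rigidity for certain partially hyperbolic $\R^k$ actions. Discrete Contin. Dyn. Syst. 13 (2005).

\bibitem{dsvx} D.~Damjanovi\'c, R.~Spatzier, K.~Vinhage, D.~Xu, The Zimmer program for partially hyperbolic actions. Preprint.

\bibitem{dv} D.~Drimbe, S.~Vaes, Superrigidity for dense subgroups of Lie groups and their actions on homogeneous spaces. arXiv:2107.06159.

\bibitem{fi} D.~Fisher, Groups acting on manifolds: around the Zimmer program. In {\it Geometry, rigidity, and group actions}, University of Chicago Press, 2011.

\bibitem{fm03} D.~Fisher, G.~Margulis, Local rigidity for cocycles. In {\it Surveys in differential geometry VIII}, International Press, 2003.

\bibitem{fm05} D.~Fisher, G.~Margulis, Almost isometric actions, property (T), and local rigidity. Invent. Math. 162 (2005).

\bibitem{fm09} D.~Fisher, G.~Margulis, Local rigidity of affine actions of higher rank groups and lattices. Ann. of Math. 170 (2009).

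\bibitem{fu} A.~Furman, A survey of measured group theory. arXiv:0901.0678.

\bibitem{go} A.~Gorodnik, Uniform distribution of orbits of lattices on spaces of frames. Duke Math. J. 122 (2004).

\bibitem{io} A.~Ioana, Cocycle superrigidity for profinite actions of property (T) groups. Duke Math. J. 157 (2011).

\bibitem{iw} K.~Iwasawa, On some types of topological groups. Ann. of Math. 50 (1949).

\bibitem{kk} A.~Katok, A.~Kononenko, Cocycles' stability for partially hyperbolic systems. Math. Res. Lett. 3 (1996).

\bibitem{kt} J.~Kleinberg, \'E.~Tardos, Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields. J. ACM 49 (2002).

\bibitem{po} S.~Popa, Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups. Invent. Math. 170 (2007).

\bibitem{pv} S.~Popa, S.~Vaes, Cocycle and orbit superrigidity for lattices in $\SL(n,\R)$ acting on homogeneous spaces. arXiv:0810.3630.

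\bibitem{pr} G.~Prasad, M.~S.~Raghunathan, Cartan subgroups and lattices in semi-simple groups. Ann. of Math. 96 (1972).

\bibitem{vsc} N.~Varopoulos, L.~Saloff-Coste, T.~Coulhon, {\it Analysis and geometry on groups}. Cambridge University Press, 1992.

\bibitem{wz} D.~Witte Morris, R.~Zimmer, Ergodic actions of semisimple Lie groups on compact principal bundles. Geom. Dedicata 106 (2004).

\bibitem{z76} R.~Zimmer, Extensions of ergodic group actions. Illinois J. Math. 20 (1976).

\bibitem{z84} R.~Zimmer, {\it Ergodic theory and semisimple groups}. Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
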